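\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{obs}[thm]{Observation}
\newtheorem{qn}[thm]{Question}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\wt}{wt}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}

\title{Chi-boundedness of graphs containing no cycles\\ with $k$ chords of many consecutive lengths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that, for all $k\ge 0$ and $\nu\ge 1$, every graph whose chromatic number is large in terms of $k$, $\nu$ and its clique number contains cycles of $\nu$ consecutive lengths, each with exactly $k$ chords. This is a common strengthening of a conjecture of Aboulker and Bousquet (2015) and of the consecutive holes conjecture of Scott and Seymour (2018).
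\end{abstract}

\section{Introduction}

We write $\chi(G)$ for the chromatic number of a graph $G$ and $\omega(G)$ for its clique number. A family of graphs is \emph{$\chi$-bounded} if some function $f$ satisfies $\chi(G)\le f(\omega(G))$ for all its members $G$. Erd\H{o}s \cite{erdos} found graphs of arbitrarily large girth and chromatic number, so forbidding finitely many graphs that contain cycles never gives a $\chi$-bounded family. Much of the subject therefore asks which infinite families of cycles are unavoidable when $\chi$ is much larger than $\omega$. A cycle in a graph has two basic parameters, its length and its number of \emph{chords} (edges of the graph that join two of its vertices and do not belong to it). These have been studied separately.

The work on lengths concerns \emph{holes}, that is, chordless cycles of length at least four. Gy\'arf\'as \cite{gyarfas} conjectured that large chromatic number and bounded clique number force an odd hole, a long hole, and a long odd hole. These conjectures were proved in \cite{odd,long,longodd}, and Scott and Seymour \cite{residue} went on to find holes in every residue class. For triangle-free graphs they proved more \cite{consec}: there are holes of any given number of consecutive lengths. They conjectured that this holds for every bound on the clique number (see \cite[1.5]{consec} and \cite[1.8]{residue}), and in \cite{residue} they obtained two long holes of consecutive lengths.

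The work on chords starts with Trotignon and Vu\v{s}kovi\'c \cite{tv}, who showed that graphs with no cycle with exactly one chord form a $\chi$-bounded family. Aboulker and Bousquet \cite{ab} conjectured the same for exactly $k$ chords, and verified it for $k\in\{2,3\}$. Lee, Letzter and Pokrovskiy \cite{llp} proved it for $k\ge10^{14}$ and for $k$ of the form $\ell(\ell-2)$. None of these results prescribes anything about the length of the cycle, not even its parity.

Our main result controls both parameters at once.

\begin{thm}\label{thm:main}
For all integers $k\ge0$ and $\nu\ge1$ there is a function $f$ with the following property. If $\chi(G)>f(\omega(G))$, then there is an integer $L$ such that, for each $i\in\{1,\dots,\nu\}$, the graph $G$ contains a cycle of length $L+i$ with exactly $k$ chords.
\end{thm}

The case $\nu=1$ is the Aboulker--Bousquet conjecture, and the case $k=0$ is the Scott--Seymour conjecture. By Erd\H{o}s's theorem, $L$ cannot be bounded in terms of $k$, $\nu$ and $\omega(G)$. Say that a set of positive integers has \emph{bounded gaps} if, for some $\nu$, it meets every interval of $\nu$ positive integers. The theorem has the following immediate consequence.

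\begin{cor}
Let $k\ge0$ and let $F$ have bounded gaps. The graphs in which no cycle with length in $F$ has exactly $k$ chords form a $\chi$-bounded family. In particular, one may prescribe the exact number of chords of a cycle together with its length modulo any integer.
\end{cor}

Section~\ref{sec:overview} outlines the proof and Section~\ref{sec:prelim} collects some standard tools. In Section~\ref{sec:one} we show how to change the length of a path by one, and in Section~\ref{sec:chords} how to close a cycle with exactly $k$ chords. Section~\ref{sec:local} treats graphs in which all balls of some large radius have small chromatic number. Section~\ref{sec:controlled} treats the remaining graphs and completes the proof.

\section{Proof overview}\label{sec:overview}

We build each cycle from two paths. The first is induced and comes in $\nu$ consecutive lengths. The second is the same for all $\nu$ cycles and supplies the $k$ chords. The first path is part of a structure that we call a \emph{frame}, which also leaves a set of large chromatic number in which to find the second. Theorem~\ref{thm:chords} shows that a frame suffices, provided balls of radius two have small chromatic number.

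To obtain $\nu$ consecutive lengths we join, in series, pairs of paths whose lengths differ by one. Lemma~\ref{lem:one} finds such a pair wherever many vertices can be reached by induced paths of equal length. The difficulty is to close the resulting chain into a cycle: its pieces may be arbitrarily long, so every available return path might have neighbours in it.

Following the scheme of \cite{scott,consec,residue}, we distinguish three cases.
\begin{itemize}
\item All balls of a suitable constant radius have small chromatic number. This is the main case. We keep both ends of the chain attached to a set of large chromatic number, by routes that are far apart. Lemma~\ref{lem:equal} turns these routes into paths of exactly equal length, and Lemma~\ref{lem:step} restores the two routes after a new pair has been added.
\item Large chromatic number can always be found in a ball of bounded radius, but not of radius two. Then the chain can be given bounded size, and closing it is easy.
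\item Large chromatic number can always be found in a ball of radius two. Here we use the only two external results that we need, from \cite{burling} and \cite{longodd}. They reduce the problem to Burling graphs and to multicovers, where we construct the cycles directly.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple. Chords of paths are defined as for cycles, and we often identify a path or walk with its vertex set. We write $\chi(X)$ for $\chi(G[X])$. A set $X$ is \emph{connected} if $G[X]$ is, and its \emph{diameter} is that of $G[X]$. Two sets are \emph{anticomplete} if they are disjoint and no edge joins them. A set $B$ \emph{covers} $Y$ if $B\cap Y=\emptyset$ and every vertex of $Y$ has a neighbour in $B$.

Let $N(X)$ be the set of vertices with a neighbour in $X$, and $N^r[X]$ the set of vertices within distance $r$ of $X$. Let $\chi^r(G)$ be the maximum of $\chi(N^r[v])$ over all vertices $v$. For $\rho\ge2$ and non-decreasing $\phi$, the graph $G$ is \emph{$(\rho,\phi)$-controlled} if $\chi(H)\le\phi(\chi^\rho(H))$ for every induced subgraph $H$.

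Fix $\kappa\ge2$ and $\tau\ge1$. \emph{Until Section~\ref{sec:final} we assume that $\omega(G)\le\kappa$, and that every induced subgraph of $G$ with no $\kappa$-clique has chromatic number at most $\tau$.} Thus $\chi(N(v))\le\tau$ for all $v$, every set $X$ with $\chi(X)>\tau$ contains a $\kappa$-clique, and no vertex is complete to a $\kappa$-clique.

A statement of the form ``if $\chi(X)$ is large then there is $Y$ with $\chi(Y)$ large'' means that for every $c$ there is $c'$ such that $\chi(X)>c'$ gives $\chi(Y)>c$. The number $c'$ may depend on $c$ and on the fixed parameters (such as $\kappa,\tau,k,\nu,\rho,\phi$), but not on $G$.

Let $X$ be connected and $x\in X$. The \emph{levels} of $X$ from $x$ are the sets $L_n$ of vertices at distance $n$ from $x$ in $G[X]$. A \emph{column} is a shortest path in $G[X]$ from $x$ to another vertex. Non-consecutive levels are anticomplete, so for every $Y\subseteq X$ some $n$ satisfies
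\[
\chi(Y\cap L_n)\ge\chi(Y)/2 .
\]
If $\chi(L_n)>\tau$ then $n\ge2$, and if $\chi(L_n)>\chi^r(G)$ then $n>r$.

The observations in the rest of this section are standard; see \cite{gyarfas,longodd,residue}.

\begin{obs}\label{obs:peel}
Let $Z$ be connected and $\emptyset\ne S\subseteq Z$, with $\chi(Z\setminus S)$ large. Then there is a connected set $Z'\subseteq Z\setminus S$, with $\chi(Z')$ large, in which some vertex of $S$ has a neighbour. If $G$ is $(\rho,\phi)$-controlled and $Z$ has diameter at most $D$, we may take $Z'$ of diameter at most $D+2\rho$.
\end{obs}

\begin{proof}
Take a component of $G[Z\setminus S]$ with maximum chromatic number. In the controlled case, take instead a ball of radius $\rho$ in $G[Z\setminus S]$ with large chromatic number, and add the interior of a shortest path in $G[Z]$ from it to $S$.
\end{proof}

Suppose that $B=\{\beta_1,\dots,\beta_n\}$ covers $Y$. For $y\in Y$ let $\iota(y)$ be the least $i$ such that $\beta_i$ is adjacent to $y$, and call $\beta_{\iota(y)}$ the \emph{father} of $y$. We say that $v$ is \emph{later} than $u$ if $\iota(v)>\iota(u)$. In that case the father of $u$ is not adjacent to $v$.

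A subset of $Y$ is \emph{graded} if adjacent vertices in it have different fathers. There is a graded subset with chromatic number at least $\chi(Y)/\tau$: properly $\tau$-colour each set of vertices with a common father, and take the best colour class.

A vertex $v$ of a graded set $Y'$ is \emph{$c$-active in $Y'$} if it has a neighbour in a connected set $Z\subseteq Y'$ such that $\chi(Z)>c$ and all vertices of $Z$ are later than $v$. We call $Z$ a \emph{witness} for $v$. When $G$ is assumed to be $(\rho,\phi)$-controlled, we also require $Z$ to have diameter at most $4\rho$.

\begin{obs}\label{obs:active}
The vertices of a graded set $Y'$ that are not $c$-active in $Y'$ have chromatic number bounded in terms of $c$.
\end{obs}

\begin{proof}
Otherwise these vertices contain a connected set $Z$ of large chromatic number, of diameter at most $2\rho$ in the controlled case. The set $S$ of vertices of $Z$ minimising $\iota$ is independent. By Observation~\ref{obs:peel}, some vertex of $S$ is $c$-active, a contradiction.
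\end{proof}

\begin{obs}\label{obs:private}
If $B$ covers a $\kappa$-clique $K$, then there are $z_1,z_2\in K$ and $u_1,u_2\in B$ such that $u_i$ is adjacent to $z_i$ and not to $z_{3-i}$, for $i=1,2$.
\end{obs}

\begin{proof}
Choose $u_1\in B$ with the most neighbours in $K$, a non-neighbour $z_2\in K$ of $u_1$, and a neighbour $u_2\in B$ of $z_2$. By the choice of $u_1$, some $z_1\in K$ is adjacent to $u_1$ and not to $u_2$.
\end{proof}

\section{Changing the length by one}\label{sec:one}

The following lemma gives two ways of reaching a vertex $x$ from a cover, namely $\beta_ix$ and $\beta_{i'}x'x$. Both can be continued into the same set of large chromatic number.

\begin{lem}\label{lem:one}
Let $B=\{\beta_1,\dots,\beta_n\}$ cover $Y$, where $\chi(Y)$ is large. Then there are adjacent vertices $x,x'\in Y$, indices $i,i'$, and a connected set $Z\subseteq Y\setminus\{x,x'\}$ with $\chi(Z)$ large, such that
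\begin{enumerate}[label=\rm(\alph*)]
\item $\beta_i$ is adjacent to $x$, and $\beta_{i'}$ is adjacent to $x'$ but not to $x$;
\item $x$ has a neighbour in $Z$, and $x'$ has none;
\item no $\beta_j$ with $j\le\max\{i,i'\}$ has a neighbour in $Z$.
\end{enumerate}
If $G$ is $(\rho,\phi)$-controlled, we may also require $Z\cup\{x\}$ to have diameter at most $7\rho$.
\end{lem}

\begin{proof}
Let $c$ be large compared with the required value of $\chi(Z)$. Let $Y_0\subseteq Y$ be graded with $\chi(Y_0)\ge\chi(Y)/\tau$, and let $Y_{j+1}$ be the set of vertices that are $c$-active in $Y_j$. By Observation~\ref{obs:active}, we may assume that $Y_{2\kappa}$ contains a $\kappa$-clique $K$. Let $w_0$ be the latest vertex of $K$.

Define a digraph $D_m$ on $Y_0$ by putting an arc $u\to v$ if $u,v$ are adjacent in $G$ and some $\beta_j$ with $j\le m$ is adjacent to $v$ but not to $u$. If $u,v$ are adjacent, $u$ is later than $v$, and $\iota(v)\le m$, then $u\to v$. Call a pair $(C,w)$ \emph{good} if
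\begin{itemize}
\item $w_0\in C\subseteq Y_0$, and $C\setminus K$ is a clique;
\item $w\in Y_{2\kappa-|C|}$ is complete to $C$ and later than every vertex of $C$;
\item $C$ induces a strongly connected subdigraph of $D_{\iota(w)}$.
\end{itemize}
Since $(C\setminus K)\cup\{w\}$ is a clique, these conditions force $|C|\le2\kappa-1$. The vertex $w_0$ has a later neighbour $w\in Y_{2\kappa-1}$, and $(\{w_0\},w)$ is good. Choose a good pair $(C,w)$ with $|C|$ maximum, let $\beta$ be the father of $w$, and consider arcs in $D_{\iota(w)}$.

If $\beta$ has a non-neighbour $u\in C$, then $u\to w\to u$, and we set $C'=C\cup\{w\}$. Otherwise $\beta$ is adjacent to $w_0$ and has a non-neighbour $z\in K\setminus C$. Then $z\to w_0\to z$, and we set $C'=C\cup\{z\}$. In both cases $C'$ is strongly connected, $C'\setminus K$ is a clique, and $|C'|=|C|+1$. Let $\Sigma=C'\cup\{w\}$. As $w\to w_0$, there is a directed path in $\Sigma$ from each of its vertices to each vertex of $C'$.

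Let $Z_0\subseteq Y_{2\kappa-|C'|}$ be a witness for $w$. The set $Z_0\cap N(\Sigma)$ is non-empty and has chromatic number at most $(2\kappa+1)\tau$. By Observation~\ref{obs:peel}, some vertex $w'$ in it has a neighbour in a connected set $Z_1\subseteq Z_0\setminus N(\Sigma)$ of large chromatic number.

The pair $(C',w')$ is not good, by the maximality of $|C|$. Hence $w'$ is not complete to $C'$. Since $w'$ has a neighbour in $\Sigma$, there is an arc $x\to x'$ in $\Sigma$ with $w'$ adjacent to $x$ and not to $x'$. Let $\beta_{i'}$ be a vertex giving this arc, let $\beta_i$ be the father of $x$, and let $Z=Z_1\cup\{w'\}$. We have $i,i'\le\iota(w)$, and all of $Z$ is later than $w$, so (a)--(c) hold. In the controlled case $Z_1$ has diameter at most $6\rho$, so $Z\cup\{x\}$ has diameter at most $6\rho+2\le7\rho$.
\end{proof}

\section{Obtaining exactly $k$ chords}\label{sec:chords}

A \emph{$\nu$-frame} $(a,X,Y,B)$ consists of a connected set $X$, a vertex $a\in X$, a subset $Y\subseteq X$, and a set $B$ disjoint from $X$, such that
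\begin{itemize}
\item $B$ covers $Y$ and is anticomplete to $\{a\}$;
\item for each $\beta\in B$ there are induced paths between $a$ and $\beta$ of $\nu$ consecutive lengths, whose interiors are anticomplete to $X\setminus\{a\}$.
\end{itemize}

\begin{thm}\label{thm:chords}
If $\chi^2(G)\le\tau$ and $G$ has a $\nu$-frame with $\chi(Y)$ large, then $G$ contains cycles of $\nu$ consecutive lengths, each with exactly $k$ chords.
\end{thm}

We shall add chords one or two at a time, using the second part of the next lemma. Its first part corrects the count by one at the very end.

\begin{lem}\label{lem:bead}
Let $X$ be connected, $x\in X$ and $Y\subseteq X$, with $\chi(Y)$ large.
\begin{enumerate}[label=\rm(\roman*)]
\item There are $z_1,z_2\in Y\setminus\{x\}$ with the following property. For $i=1,2$ let $\beta_i\notin X$ be a neighbour of $z_i$ that has at most one neighbour in $P-x$, for every induced path $P$ of $G[X]$ starting at $x$. Then, for some $i$, there is a path $P$ in $G[X]$ from $x$ to $z_i$ with exactly one chord, such that $z_i$ is the only neighbour of $\beta_i$ in $P-x$.
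\item There are a connected set $Z\subseteq Y$ with $\chi(Z)$ large, a vertex $w\in X$ with a neighbour in $Z$, and $x$--$w$ paths $P^*,R_1,\dots,R_4$ in $G[X]$, with the following properties. Apart from $w$, all five paths are anticomplete to $Z$. The paths $R_i$ are induced, $P^*$ has one or two chords, and at most six vertices of $P^*$ lie outside $R_1\cup\dots\cup R_4$.
\end{enumerate}
\end{lem}

\begin{proof}
Take levels $L_j$ of $X$ from $x$, and $n\ge2$ with $\chi(Y\cap L_n)$ large. Order the cover $L_{n-1}$ arbitrarily, and pass to a graded subset of $Y\cap L_n$ of large chromatic number. By Observation~\ref{obs:active}, it contains a vertex $v$ with a witness $Z_0$ of large chromatic number. Take levels $L'_j$ of $Z_0\cup\{v\}$ from $v$, and $n'\ge2$ with $\chi(L'_{n'})$ large. For a large $c$, the vertices that are $c$-active in $L'_{n'}$ (still with respect to $L_{n-1}$) contain a $\kappa$-clique. Apply Observation~\ref{obs:private} to this clique and the cover $L'_{n'-1}$, obtaining $z_1,z_2,u_1,u_2$. For $i=1,2$ define the following induced paths starting at $x$.
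\begin{itemize}
\item $E_i$ is a column from $x$ to the father $h_i\in L_{n-1}$ of $z_i$.
\item $F_i$ consists of a column from $x$ to the father of $v$, the vertex $v$, a column of $Z_0\cup\{v\}$ from $v$ to $u_i$, and then $z_i$ and $z_{3-i}$.
\end{itemize}
The two columns from $v$ contain an induced $u_1$--$u_2$ path. Together with $u_1z_1z_2u_2$ it forms a hole $H\subseteq L_n$, and $V(H)\subseteq F_1\cup F_2$. Note that $E_i-h_i$ is anticomplete to $L_n$.

(i) Both $F_1$ and $F_2$ contain $z_i$, so $\beta_i$ has no other neighbour in $H$. Both $z_1$ and $z_2$ can be reached from $x$ by an induced path extending $E_1$, so neither $\beta_1$ nor $\beta_2$ has a neighbour in $E_1-x$. It is therefore enough to find a path in $E_1\cup H$ from $x$ to $z_1$ or $z_2$ with exactly one chord.

If $h_1$ is adjacent to $z_2$, take $E_1z_1z_2$. If $z_1$ is the only neighbour of $h_1$ in $H$, follow $E_1$ and then the path $H-z_1z_2$ from $z_1$ to $z_2$. Otherwise let $p'$ be the first neighbour of $h_1$ after $z_1$ on this path; follow $E_1$, step to $p'$, and go back along the path to $z_1$. The unique chord is $h_1z_2$, $z_1z_2$ or $h_1z_1$, respectively.

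(ii) Let $Z_1\subseteq L'_{n'}$ be a witness for the later of $z_1,z_2$, and let $\Sigma=\{z_1,z_2,u_1,u_2\}$. Then $Z_1$ is anticomplete to $E_i$ and to $F_i\setminus\Sigma$, for $i=1,2$. Observation~\ref{obs:peel} gives a connected set $Z\subseteq Z_1\setminus N(\Sigma)$ of large chromatic number, and $w\in Z_1\cap N(\Sigma)$ with a neighbour in $Z$.

For $i=1,2$, take an induced $x$--$w$ path inside $E_i\cup\Sigma\cup\{w\}$, and another inside $F_i\cup\Sigma\cup\{w\}$. These are $R_1,\dots,R_4$. The first contains $E_i-h_i$. The second contains $F_i\setminus\Sigma$, because only the last vertex of $F_i\setminus\Sigma$ has neighbours in $\Sigma\cup\{w\}$. So it suffices to find $P^*$ in $E_1\cup E_2\cup F_1\cup F_2\cup\{w\}$.

If $w$ has two neighbours on some $F_i$, follow $F_i$ to the second one and step to $w$. This path has one chord. Otherwise $w$ is adjacent in $H$ either to exactly $u_1$ and $u_2$, or to a single vertex $q\in\Sigma$.

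In the former case follow $F_1$ to $u_1$, go to $u_2$ (directly if possible, and via $z_1,z_2$ otherwise), and step to $w$. One chord is $u_1w$. The only other possible chord joins $u_2$ to the predecessor of $u_1$ on $F_1$.

In the latter case choose $i$ such that $z_iq$ is an edge of $H$. If $h_i$ is adjacent to $q$, take $E_iz_iqw$, with one chord. If $z_i$ is the only neighbour of $h_i$ in $H$, follow $E_i$, then the path $H-z_iq$ from $z_i$ to $q$, and step to $w$; again there is one chord. Otherwise let $p'$ be the first neighbour of $h_i$ after $z_i$ on $H-z_iq$. Follow $E_i$, step to $p'$, go back to $z_i$, and continue to $q$ and $w$. The chords are $h_iz_i$ and possibly $p'q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chords}]
Suppose that the cycles do not exist. For each $y\in Y$ fix a neighbour $\beta(y)\in B$. For a path $P$ in $G[X]$ starting at $a$ and for $\beta\in B$, let $\wt(P,\beta)$ be the number of chords of $P$ plus the number of neighbours of $\beta$ in $P$. If $P$ ends at a neighbour of $\beta$, then $P$ and $\beta$ complete each of the $\nu$ paths of the frame to a cycle with exactly $\wt(P,\beta)-1$ chords. Hence
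\begin{equation}\label{eq:no}
\text{no path from $a$ in $G[X]$ that ends at a neighbour of $\beta$ has $\wt(P,\beta)=k+1$.}
\end{equation}

A \emph{$j$-state} consists of a path $P$ in $G[X]$ from $a$ to some vertex $x$, a connected set $X'\subseteq X$ containing $x$, and a set $Y'\subseteq (Y\cap X')\setminus\{x\}$, such that $P-x$ is anticomplete to $X'\setminus\{x\}$ and $\wt(P,\beta(y))=j$ for all $y\in Y'$. The one-vertex path $a$, with $X$ and $Y\setminus\{a\}$, is a $0$-state. We reach a contradiction by showing, for $j=k,k-1,\dots,0$ in turn, that there is no $j$-state with $\chi(Y')$ large.

Take such a $j$-state. Extending $P$ by a path $P'$ of $G[X']$ starting at $x$ increases the weight by the number of chords of $P'$ plus the number of neighbours of $\beta(y)$ in $P'-x$. By truncating $P'$ and using \eqref{eq:no}, we see that
\begin{equation}\label{eq:few}
\text{if $P'$ is induced and $y\in Y'$, then $\beta(y)$ has at most $k-j$ neighbours in $P'-x$.}
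\end{equation}
An induced path from $x$ to $y$ now shows that $j\ne k$. If $j=k-1$, then by \eqref{eq:few} we may apply Lemma~\ref{lem:bead}(i) to $X',x,Y'$ with $\beta_i=\beta(z_i)$. This gives an extension of weight $k+1$, contrary to \eqref{eq:no}.

Let $j\le k-2$, and apply Lemma~\ref{lem:bead}(ii) to $X',x,Y'$. Discard the vertices of $Z$ within distance two of $P^*\setminus(R_1\cup\dots\cup R_4)$; they have chromatic number at most $6\tau$. By \eqref{eq:few}, what remains has a subset $Y''$ of large chromatic number on which, for each $i$, the number $n_i\le k-j$ of neighbours of $\beta(y)$ in $R_i-x$ is constant.

If some $n_i$ is positive, extend $P$ by $R_i$. Otherwise no $\beta(y)$ with $y\in Y''$ has a neighbour in $P^*-x$, and we extend $P$ by $P^*$. With $Z\cup\{w\}$ and $Y''$, this gives a $j'$-state with $j<j'\le k$, a contradiction.
\end{proof}

\section{Graphs whose balls have small chromatic number}\label{sec:local}

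The aim of this section is the following theorem.

\begin{thm}\label{thm:local}
Let $\rho=30\cdot64^{\nu}$. If $\chi^\rho(G)\le\tau$ and $\chi(G)$ is large, then $G$ has a $\nu$-frame with $\chi(Y)$ large.
\end{thm}

We assume that $\chi^\rho(G)\le\tau$ throughout the section. Let $R$ be an induced subgraph of $G$, with $a,b\in V(R)$ and $X\subseteq V(R)$. We call $(R,a,b,X)$ a \emph{$d$-link} if $d\le\rho/10$ and $R$ has connected sets $Z\supseteq X\cup\{a\}$ and $M\ni b$ such that
\[
\dist_R(Z,M)\ge3d\qquad\text{and}\qquad\dist_R(x,M)\le4d\ \text{ for all }x\in X.
\]
In the next three lemmas, distances and neighbourhoods are taken in $R$.

\begin{lem}\label{lem:two}
Let $(R,a,b,X)$ be a $d$-link and let $Y\subseteq X$ with $\chi(Y)>\tau$. Then $R$ contains induced paths from $a$ to $Y$ and from $b$ to $Y$ that are at distance at least $d$ from each other.
\end{lem}

\begin{proof}
For $y\in Y$ let $S_y$ be a shortest path from $y$ to $M$. Follow a path in $Z$ from $a$ towards $Y$ up to the first vertex $v$ within distance $d$ of some $S_y$, say of $u\in S_{y_1}$. Continue by a shortest path to $u$, and along $S_{y_1}$ to $y_1$. This walk stays at distance at least $2d$ from $M$, and from $v$ onwards it lies in $N^{5d}[y_1]$. As $\chi(Y)>\tau$, some $y_2\in Y$ is at distance more than $10d$ from $y_1$. The walk is then at distance at least $d$ from the connected set $M\cup S_{y_2}$. Take induced paths inside these two sets.
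\end{proof}

\subsection{Paths of equal length}

The structure in the next lemma is similar to a shower with a recirculator from \cite{consec}. The point is that its two ends are prescribed in advance. One step of the proof reroutes a path along a shortest path, as in the augmenting path proof of Menger's theorem.

\begin{lem}\label{lem:equal}
Let $r\ge10$, and let $(R,a,b,X)$ be a $16r$-link with $\chi(X)$ large. Then we can write $\{a,b\}=\{s,t\}$ and find in $R$ a connected set $Y\subseteq X$, a subset $Y'\subseteq Y$ with $\chi(Y')$ large, a connected set $T\ni t$ meeting $Y$, and induced $s$--$y$ paths $K_y$ for $y\in Y'$, such that
\begin{enumerate}[label=\rm(\alph*)]
\item the paths $K_y$ all have the same length, and are anticomplete to $T$;
\item if $v\in K_y$ and $\dist(v,Y)\le r$, then the subpath of $K_y$ from $v$ to $y$ has length $\dist(v,Y)$.
\end{enumerate}
\end{lem}

\begin{proof}
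Choose a connected set $Y\subseteq X$ of large chromatic number whose vertices all have the same distance $n$ from $a$. The \emph{height} of a vertex is $\eta(v)=n-\dist(a,v)$. The \emph{slack} of a walk from $u$ to $v$ is its length minus $\eta(u)-\eta(v)$. Slack is non-negative, additive under concatenation, and at most twice the length. For $y\in Y$ fix a shortest $y$--$a$ path $C_y$. Write $C_y(j)$ for its vertex of height $j$, and $C_y[i,j]$ for its subpath between heights $i$ and $j$. Going down $C_y$ has slack zero.

\medskip\noindent\textbf{Step 1: a comb.}
Fix $y_0\in Y$ and let $C=C_{y_0}$. For $y\in Y$ let $h(y)$ be the least $j$ with $\dist(C_y(j),C)\le5$, and let $F_y=C_y[0,h(y)]$. Let $J_y$ be a shortest path from $C_y(h(y))$ to $C(h(y))$; its length is at most $10$. Choose $y_1\in Y$ maximising $h(y_1)$, and write $h=h(y_1)$. Some vertex of $Y$ is at distance more than $10$ from $y_0$, so $h\ge1$. Consequently $\dist(F_{y_1},C)\ge5$. Put
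\[
\Gamma=C[0,h]\cup\bigcup_{y\in Y}F_y .
\]
The \emph{ascent} $A_y$ is the walk from $y$ along $F_y$ and $J_y$, and then up $C$ to $C(h)$. It lies in $N^5[\Gamma]$, and its reverse has slack at most $10$.

\medskip\noindent\textbf{Step 2: two approaches.}
Take the paths from $a$ and $b$ to $Y$ given by Lemma~\ref{lem:two}, and stop each at its first vertex in $N^r[\Gamma]$. Let $j\ge h$ be least such that one of the resulting paths comes within distance $6r$ of $C(j)$; this exists because $C(n)=a$. Stop that path at its first vertex $q_1$ within distance $6r$ of $C(j)$, and call it $P_1$. Call the other path $P_2$, and its last vertex $q_2$. We have $\dist(P_1,P_2)\ge16r$, and
\begin{equation}\label{eq:far}
\dist(P_i-q_i,\Gamma)>r\ \ (i=1,2),\qquad \dist\big((P_1-q_1)\cup P_2,\ C[h,j]\big)>6r .
\end{equation}

\medskip\noindent\textbf{Step 3: two descents.}
Define a walk $D_2$ as follows. Go from $q_2$ to $\Gamma$ by a shortest path, and then down $C$ or some $F_y$ to $Y$. However, if this walk comes within distance $2$ of $C[0,h]$ or $F_{y_1}$, then at the first such vertex move to that path by a shortest route, and go down it instead. The slack of $D_2$ is at most $2r+4$, and $D_2-q_2\subseteq N^{r-1}[\Gamma]$. Since $\dist(F_{y_1},C)\ge5$, one of $C[0,h]$ and $F_{y_1}$, say $L$, is at distance at least $3$ from $D_2$.

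Let $D_1$ go from $q_1$ to $C(j)$ by a shortest path, down $C$ to $C(h)$, along $J_{y_1}$ if $L=F_{y_1}$, and down $L$ to $Y$. Its slack is at most $12r+10\le13r$.

We claim that $\dist(D_1,D_2)\ge3$. Suppose that $u\in D_1$ and $v\in D_2$ are at distance at most $2$, so that $u\notin L$. We have $\eta(q_2)\le h+r$ and $\eta(v)\ge\eta(u)-2$. The bound on the slack of $D_2$ gives
\[
\dist(q_2,u)\le h-\eta(u)+3r+8 .
\]
If $u\in C[h,j]\cup J_{y_1}$, then $\eta(u)\ge h-5$ and $\dist(q_2,C[h,j])\le3r+23<6r$, contrary to \eqref{eq:far}. Otherwise $u$ lies between $q_1$ and $C(j)$. Then $\eta(u)\ge h-6r$, so $\dist(q_2,q_1)\le15r+8<16r$, again a contradiction. This proves the claim.

Every vertex of $D_1\cup D_2$ other than $q_1,q_2$, and every vertex of every ascent, lies in $N^{r-1}[\Gamma]\cup N^{6r-1}[C[h,j]]$. By \eqref{eq:far}, for $i=1,2$,
\begin{equation}\label{eq:anti}
\text{$P_i-q_i$ is anticomplete to $(D_1\cup D_2)-q_i$ and to all ascents.}
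\end{equation}

\medskip\noindent\textbf{Step 4: the paths $K_y$.}
Each ascent $A_y$ ends in $D_1$. Let $A'_y$ be its initial part, up to the first vertex in $N^1[D_1\cup D_2]$. This vertex lies in $N^1[D_i]$ for a unique $i=i(y)$, and $A'_y$ is anticomplete to $D_{3-i}$.

Discard $y$ if $h(y)<9r$, or if $C_y[0,9r-1]$ meets $N^1[D_1\cup D_2]$. In the first case $\dist(y,y_0)\le18r+10$. In the second, $y$ is within distance $9r$ of a vertex of some $D_i$ of height at most $9r$. By the slack bounds, $y$ is then within distance $31r$ of the last vertex of $D_i$. So the discarded vertices have chromatic number at most $3\tau$.

Let $y$ be a remaining vertex and $i=i(y)$. Let $W_y$ be the walk that starts at $q_i$, follows $D_i$ to a vertex equal or adjacent to the last vertex of $A'_y$, and then follows $A'_y$ backwards to $y$. Its slack is at most $13r+2+10\le15r$. It ends by going down $C_y[0,9r]$, so all its earlier vertices have height at least $9r-15r/2>r+1$.

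A shortest $q_i$--$y$ path inside the vertex set of $W_y$ therefore has length between $\eta(q_i)$ and $\eta(q_i)+15r$. It ends with $C_y[0,r+1]$, and its other vertices have height more than $r+1$. Let $K_y$ be $P_i$ followed by this path. By \eqref{eq:anti}, $K_y$ is induced. It satisfies (b) by \eqref{eq:far} and because $\dist(v,Y)\ge\eta(v)$ for all $v$. It is anticomplete to $P_{3-i}\cup D_{3-i}$, by \eqref{eq:anti} and the claim.

There are at most $2(15r+1)$ possibilities for $i(y)$ and the length of $K_y$. Choose $Y'$ of large chromatic number on which both are constant. Let $s$ be the first vertex of $P_i$, and let $T=P_{3-i}\cup D_{3-i}$.
\end{proof}

\subsection{Restoring the link}

We now apply Lemma~\ref{lem:one} at the ends of the paths $K_y$. The freedom to order the cover is what allows us to recover a link afterwards. We order it opposite to the order in which a search from $t$ discovers it.

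\begin{lem}\label{lem:step}
Let $d\ge3$, and let $(R,a,b,X)$ be a $64d$-link with $\chi(X)$ large. Then we can write $\{a,b\}=\{s,t\}$ and find a $d$-link $(R',x,t,X')$, with $R'\subseteq R$ and $\chi(X')$ large, and induced $s$--$x$ paths $Q,Q'$ in $R$ whose lengths differ by one, such that $(Q\cup Q')-x$ is anticomplete to $R'-x$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:equal} with $r=4d$. The set $W=T\cup N^{3d}[Y]$ is connected. Take its levels from $t$, and a level $L_n$ such that $Y_1=Y'\cap L_n$ has large chromatic number; then $n>3d$. Let $M=L_0\cup\dots\cup L_{n-3d}$. Every path of length at most $3d$ starting in $Y_1$ lies in $W$, so every vertex of $Y_1$ is at distance exactly $3d$ from $M$. List $M$ as $m_1=t,m_2,\dots$ level by level, so that all initial segments are connected.

Let $B$ be the set of penultimate vertices of the paths $K_y$ with $y\in Y_1$. Then $B$ covers $Y_1$. For each $\beta\in B$ choose one such path through it and delete its last vertex, obtaining an $s$--$\beta$ path $K_\beta$. By Lemma~\ref{lem:equal}(b), $K_\beta-\beta$ is anticomplete to $Y$, and
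\begin{equation}\label{eq:normal}
\text{if $v\in K_\beta$ and $\dist(v,Y)\le j\le 4d$, then $\dist(v,\beta)\le j-1$.}
\end{equation}
Let $\psi(\beta)$ be the least $i$ with $\dist(m_i,\beta)\le3d+1$. Since $K_\beta$ is anticomplete to $T$, it follows from \eqref{eq:normal} that $K_\beta$ is anticomplete to $\{m_i:i<\psi(\beta)\}$.

Order $B$ so that $\psi$ is non-increasing, and apply Lemma~\ref{lem:one} to $B$ and $Y_1$. We obtain $x,x',Z$ and two vertices $\beta,\beta'\in B$, such that $Q=K_\beta x$ and $Q'=K_{\beta'}x'x$ are induced paths. Their lengths differ by one, and $(Q\cup Q')-x$ is anticomplete to $Z$. Put
\[
i_0=\min\{\psi(\beta),\psi(\beta')\},\qquad M'=\{m_i:i<i_0\},\qquad X'=Z\setminus N^{6d+7}[x].
\]
Then $\chi(X')$ is large, and $M'$ is anticomplete to $Q\cup Q'$.

Let $z\in X'$. By Lemma~\ref{lem:one}(c), $z$ has a neighbour $\gamma\in B$ with $\psi(\gamma)\le i_0$. Equality would put $m_{i_0}$ within distance $3d+1$ both of $\gamma$ and of one of $\beta,\beta'$, giving $\dist(z,x)\le6d+5$. So $\psi(\gamma)<i_0$. Thus $t\in M'$ and $\dist(z,M')\le3d+2$.

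Moreover, $N^{3d+2}[z]$ is anticomplete to $Q\cup Q'$. Indeed, by \eqref{eq:normal}, a vertex of $Q\cup Q'$ within distance $3d+3$ of $z$ would be within distance $3d+4$ of $x$, giving $\dist(z,x)\le6d+7$.

Let $R'$ be induced on $M'\cup Z\cup\{x\}\cup N^{3d+2}[X']$. The connected sets $Z\cup\{x\}$ and $M'$ show that $(R',x,t,X')$ is a $d$-link.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $d_i=3\cdot64^{\nu+1-i}$. For $i=1,\dots,\nu$ we find a $d_i$-link $(R,a,b,X)$ with $\chi(X)$ large, and induced $a$--$b$ paths in $G$ of $i$ consecutive lengths, whose interiors are anticomplete to $R-\{a,b\}$.

For $i=1$ write $d=d_1$. Take levels $L_j$ of a component of $G$ with maximum chromatic number, and a connected set $Z_0\subseteq L_n$ of large chromatic number. Then $n>\rho=10d$. Choose $\beta\in L_{n-1}$ with a neighbour in $Z_0$, and let $b$ be the vertex in $L_{n-3d}$ of a column to $\beta$. Observation~\ref{obs:peel} gives a connected set $Z'\subseteq Z_0\setminus N(\beta)$ of large chromatic number, and $a\in Z_0\cap N(\beta)$ with a neighbour in $Z'$. Put
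\[
Z=Z'\cup\{a\},\qquad M=\{b\}\cup L_0\cup\dots\cup L_{n-3d-1},\qquad X=Z'\setminus N^{7d}[a],
\]
and let $R$ be induced on $M\cup Z\cup N^{3d+1}[X]$. This gives a $d$-link. The path that follows the column from $b$ to $\beta$ and then steps to $a$ is as required.

To pass from $i$ to $i+1$, apply Lemma~\ref{lem:step} and extend each of the $i$ paths by $Q$ or by $Q'$. This gives induced $t$--$x$ paths of $i+1$ consecutive lengths, whose interiors are anticomplete to $R'-\{x,t\}$.

Finally, as $d_\nu=16\cdot12$, we can apply Lemma~\ref{lem:equal} with $r=12$. Let $B$ be the set of penultimate vertices of the paths $K_y$. Extending the $\nu$ paths from $s$ along the paths $K_y-y$ shows that $(t,T\cup Y,Y',B)$ is a $\nu$-frame.
\end{proof}

\section{Controlled graphs}\label{sec:controlled}

\subsection{Radius greater than two}

The chains below are similar to the comets of \cite{residue}.

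\begin{lem}\label{lem:rho}
If $G$ is $(\rho,\phi)$-controlled, $\chi^2(G)\le\tau$, and $\chi(G)$ is large, then $G$ has a $\nu$-frame with $\chi(Y)$ large.
\end{lem}

\begin{proof}
Take levels $L_j$ of a component with maximum chromatic number, and $n$ with $\chi(L_n)$ large. Apply Observation~\ref{obs:active} to a graded subset of $L_n$, with cover $L_{n-1}$. We get a vertex $x_1\in L_n$, with father $\beta_0$, and a connected set $X_1\subseteq L_n$ containing $x_1$. The set $X_1$ has large chromatic number and diameter at most $7\rho$, and $x_1$ is the only neighbour of $\beta_0$ in it.

Suppose that $x_i\in X_i$ are given, where $X_i$ is connected, with large chromatic number and diameter at most $7\rho$. Take levels of $X_i$ from $x_i$, and apply Lemma~\ref{lem:one} to a level of large chromatic number, covered by the previous level. Set $x_{i+1}=x$ and $X_{i+1}=Z\cup\{x\}$. Extending columns gives two induced $x_i$--$x_{i+1}$ paths in $X_i$, of length at most $7\rho+1$, whose lengths differ by one. Apart from $x_{i+1}$, they are anticomplete to $Z$.

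Let $a=x_\nu$ and $X=X_\nu$. Concatenating gives induced $x_1$--$a$ paths of $\nu$ consecutive lengths, whose union $S$ has bounded size. So $Y=X\setminus N^2[S]$ has large chromatic number. The set $B$ of vertices of $L_{n-1}$ with a neighbour in $Y$ is anticomplete to $S$. For $\beta\in B$, take an induced $x_1$--$\beta$ path inside the union of $\{x_1\}$ and columns to $\beta_0$ and to $\beta$. Its interior is anticomplete to $X_1\setminus\{x_1\}$. Adding it to the $\nu$ paths shows that $(a,X,Y,B)$ is a $\nu$-frame.
\end{proof}

\subsection{Radius two}

A \emph{multicover} of a set $C$ is a family $(x_i,N_i)_{i\in I}$ such that the sets $\{x_i\}$, $N_i$ and $C$ are pairwise disjoint, each $N_i$ covers $C$, and each $x_i$ is complete to $N_i$ and anticomplete to $C$ and to $\{x_j\}\cup N_j$ for all $j\ne i$. It is \emph{large} if both $|I|$ and $\chi(C)$ are large. A multicover obtained by shrinking $I$, $C$ and the sets $N_i$ is \emph{contained} in the original one.

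A \emph{marked graph} is a graph with a distinguished independent set of \emph{marked} vertices. Let $\B_1$ be an edge with one marked end. To form $\B_{r+1}$ from $\B_r$, add for each marked vertex $a$ a disjoint copy $\B^a$ of $\B_r$, with its marks, and an unmarked vertex $b^a$. Join $b^a$ to the neighbours of $a$ in $\B_r$ and to the marked vertices of $\B^a$. This is the version of Burling's construction used in \cite{burling}.

We use two results. The first is the main technical lemma of \cite[Section~2]{burling}, combined with the fact, proved there, that $\B_r$ is an induced subgraph of the $2r$-th Burling graph. (Our multicovers are called independent multicovers in that paper.)

\begin{thm}[Abrishami et al.\ \cite{burling}]\label{thm:burling}
Fix $r$ and $\phi$. If $G$ is $(2,\phi)$-controlled and $\chi(G)$ is large, then $G$ contains an induced copy of $\B_r$ or a large multicover.
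\end{thm}

The second is \cite[4.4]{longodd}, in the form restated in \cite[2.5]{residue}.

\begin{thm}[Chudnovsky, Scott, Seymour and Spirkl \cite{longodd}]\label{thm:crest}
Fix $n$. Every large multicover contains a large multicover $(x_i,N_i)_{i\in I}$ of a set $C$ for which there are distinct vertices $a_p$ and $a_{p,i}$ ($1\le p\le n$, $i\in I$), outside $C$ and all the sets $\{x_i\}\cup N_i$, with the following property. Each $a_{p,i}$ is adjacent to $a_p$ and to $x_i$. Every other edge between two of the new vertices, or between a new vertex and $C\cup\bigcup_i(\{x_i\}\cup N_i)$, has the form $a_{p,i}a_{p',i}$.
\end{thm}

We call $x_ia_{p,i}a_pa_{p,j}x_j$ a \emph{connector}. Connectors with distinct values of $p$ and disjoint pairs of ends are anticomplete.

Burling graphs are known to contain fan-like graphs (compare \cite{chandeliers,pt}). We give a short proof of what we need.

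\begin{lem}\label{lem:burling}
For every $\ell\ge2k+4$, the graph $\B_r$ contains a cycle of length $\ell$ with exactly $k$ chords, for all sufficiently large $r$.
\end{lem}

\begin{proof}
The class of induced marked subgraphs of the graphs $\B_r$ is closed under the following operations.
\begin{enumerate}[label=(\arabic*)]
\item Adding an isolated marked vertex (take a marked vertex of some $\B^a$).
\item Adding an unmarked vertex adjacent to exactly the marked vertices (place the graph in $\B^a$ and add $b^a$).
\item Unmarking a vertex $a$, and optionally attaching to it a marked pendant vertex (replace $a$ by $b^a$, and optionally add a marked vertex of $\B^a$).
\end{enumerate}
Start with isolated marked vertices $z,a_1$, and add $b_0$ by (2). For $i=1,\dots,k$, add $a_{i+1}$ by (1), add $b_i$ by (2), and unmark $a_i$. This gives an induced path $b_0a_1b_1\cdots b_ka_{k+1}$, where $z$ is adjacent to exactly the vertices $b_i$, and only $z$ and $a_{k+1}$ are marked. Lengthen the path $\ell-2k-4$ times by (3), and close a cycle through $z$ by (2). Its chords are $zb_1,\dots,zb_k$.
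\end{proof}

The next lemma and its proof are adapted from \cite[2.1]{residue}.

\begin{lem}\label{lem:separate}
Fix $m$ and $c$. Every large enough multicover $(x_i,N_i)_{i\in I}$ of a set $C$ admits a $\kappa$-clique $K\subseteq C$, a set $J\subseteq I$ of size $m$, and sets $H_j\subseteq N_j$ covering $K$, for $j\in J$, with the following property. It contains a multicover with $m$ indices, of a set with chromatic number more than $c$, all of whose vertices (including that set) are anticomplete to $K\cup\bigcup_{j\in J}(\{x_j\}\cup H_j)$.
\end{lem}

\begin{proof}
We use induction on the clique number $t\le\kappa$ of $G[\bigcup_iN_i]$; the case $t=0$ is vacuous. Let $m_0$ indices and chromatic number more than $c_0$ suffice for all smaller values of $t$. We may assume that $|I|=2(2m+\kappa mm_0)$.

Start with $C_1=C_2=C$, and process the indices one at a time. At index $i$, suppose that $\chi(C_1),\chi(C_2)>2c'+\tau$. Choose $A_i\subseteq N_i$ minimal such that $\chi(N(A_i)\cap C_1)>c'$ or $\chi(N(A_i)\cap C_2)>c'$; say the former holds. By minimality, $\chi(N(A_i)\cap C_2)\le c'+\tau$. Replace $C_1$ by $C_1\cap N(A_i)$ and $C_2$ by $C_2\setminus N(A_i)$. Both still have chromatic number more than $c'$.

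At the end, $C_1$ and $C_2$ are disjoint and have large chromatic number. By symmetry, we may assume that for a set $I'$ of half of the indices, $A_i$ covers $C_1$ and is anticomplete to $C_2$. Choose a $\kappa$-clique $K\subseteq C_2$, a set $J\subseteq I'$ of size $m$, and sets $H_j\subseteq N_j$ of size at most $\kappa$ covering $K$. Let $H=\bigcup_{j\in J}H_j$, and delete $N(K\cup H)$ from $C_1$.

For $y\in C_1$ and $i\in I'\setminus J$ choose a neighbour $f_i(y)\in A_i$. Pass to a subset $C'\subseteq C_1$ of large chromatic number on which, for each $p\in H$, the set $I_p$ of indices $i$ with $f_i(y)$ adjacent to $p$ does not depend on $y$. Let $N_i'=\{f_i(y):y\in C'\}$.

If some $I_p$ has size at least $m_0$, then $\bigcup_{i\in I_p}N'_i\subseteq N(p)$ has clique number less than $t$, and we apply induction. Otherwise at least $m$ indices of $I'\setminus J$ lie in no $I_p$. The corresponding pairs $(x_i,N'_i)$ form the required multicover of $C'$.
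\end{proof}

\begin{lem}\label{lem:multi}
If $G$ has a large multicover, then it contains cycles of $\nu$ consecutive lengths, each with exactly $k$ chords.
\end{lem}

\begin{proof}
Apply Theorem~\ref{thm:crest} with $n=\nu+2k$. Then apply Lemma~\ref{lem:separate} repeatedly, to obtain $\nu+k$ pairwise anticomplete sets of the form $K\cup\bigcup_{j\in J}(\{x_j\}\cup H_j)$, each with $|J|$ large.

Consider one of these sets. Apply Observation~\ref{obs:private} to $K$ and each $H_j$, and then the pigeonhole principle and Ramsey's theorem. We obtain $y,z\in K$ and four indices in $J$, say $1,2,3,4$, with vertices $y_j,z_j\in H_j$ as follows. Each $y_j$ is adjacent to $y$ and not to $z$, each $z_j$ is adjacent to $z$ and not to $y$, and both $\{y_1,\dots,y_4\}$ and $\{z_1,\dots,z_4\}$ are independent. We can use this set in either of two ways.

\emph{To adjust the length.} The path $x_1z_1zz_2x_2$ is induced and has length four. One of $x_1z_1y_2x_2$ and $x_1z_1zyy_2x_2$ is an induced path, of length three or five.

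\emph{To add one chord.} If $z_i$ is adjacent to $y_j$ for some $i\in\{1,2\}$ and $j\in\{3,4\}$, then $x_iz_izyy_jx_j$ has exactly one chord. Otherwise, join $x_1z_1zz_2x_2$ to $x_3y_3yy_4x_4$ by a connector from $x_2$ to $x_3$. The resulting path has the unique chord $zy$.

Use $\nu$ of the sets in the first way and $k$ in the second. Join the resulting paths cyclically by connectors, using a different $a_p$ for every connector. No $x_i$ lies in two connectors, so no further chords appear. Each of the first $\nu$ sets offers two lengths that differ by one, and this gives the required cycles.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:final}

Fix $k$ and $\nu$. Let $\C_\kappa$ be the family of graphs with clique number at most $\kappa$ that do not contain cycles with exactly $k$ chords of $\nu$ consecutive lengths. It is closed under taking induced subgraphs. We show by induction on $\kappa$ that its members have bounded chromatic number, the case $\kappa\le1$ being trivial. Let $\kappa\ge2$, and let $\tau_0\ge1$ be a bound for $\C_{\kappa-1}$. Then every graph in $\C_\kappa$ satisfies the standing assumption of Section~\ref{sec:prelim}, for every $\tau\ge\tau_0$.

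Let $\rho=30\cdot64^\nu$. By Theorems~\ref{thm:local} and~\ref{thm:chords}, for each $\tau\ge\tau_0$ the graphs in $\C_\kappa$ with $\chi^\rho(G)\le\tau$ have bounded chromatic number. So there is $\phi$ such that every graph in $\C_\kappa$ is $(\rho,\phi)$-controlled.

By Lemma~\ref{lem:rho} and Theorem~\ref{thm:chords}, for each $\tau\ge\tau_0$ the graphs in $\C_\kappa$ with $\chi^2(G)\le\tau$ have bounded chromatic number. So there is $\phi'$ such that every graph in $\C_\kappa$ is $(2,\phi')$-controlled.

By Lemma~\ref{lem:burling}, there is $r$ such that no graph in $\C_\kappa$ contains an induced $\B_r$. By Lemma~\ref{lem:multi}, none has a large multicover. Theorem~\ref{thm:burling} now bounds their chromatic number. \qed

\section{Conclusion}

We have shown that large chromatic number and bounded clique number force cycles with any prescribed number of chords and with many consecutive lengths. In our proof the integer $L$ depends on $k$, because adding a chord may lengthen the cycle by an unbounded amount. It is natural to ask whether this can be avoided.

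\begin{qn}
Let $\nu\ge1$, and let $\chi(G)$ be large in terms of $\nu$ and $\omega(G)$. Must there be an integer $L$ such that, for all $0\le i,j\le\nu$, the graph $G$ has a cycle of length $L+i$ with exactly $j$ chords?
\end{qn}

Our argument also gives no lower bound on the number of consecutive lengths in terms of $L$, since each additional length costs at least a constant factor in chromatic number. For cycles with any number of chords, Liu and Montgomery \cite{lm} proved that large chromatic number forces all odd lengths in some interval $[\ell,C\ell]$, with $C$ arbitrarily large. We have not been able to prove the analogue for holes.

\begin{qn}
Let $C>1$, and let $\chi(G)$ be large in terms of $C$ and $\omega(G)$. Must $G$ have holes of all lengths in $[\ell,C\ell]$, for some integer $\ell$?
\end{qn}

\end{document}
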